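\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\heat}{(\partial_t-\partial_x^2)}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\step}[2]{\medskip\noindent\textsc{Step} #1: \emph{#2.}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}

\title[A phase transition on the line]{A phase transition for stochastic reaction diffusion equations on the line}
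\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a scalar reaction diffusion equation on the real line, with cubic damping and additive space-time white noise, which has two distinct stationary solutions. The only departure from equilibrium is a bounded external field which depends on time but not on space, and which is switched off most of the time.

The equation is local, translation invariant and order preserving, and its noise is non-degenerate. Such one-dimensional systems are commonly expected to forget their initial and boundary values. Ours comes down from infinity but remembers one bit forever.

The proof is an induction on scales. Its main idea is to store information in random patterns created by the noise itself, which frees the room needed to correct the errors caused by the same noise.
\end{abstract}
\maketitle

\section{Introduction}

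This article concerns the long-time behaviour of the equation
\begin{equation}\label{eq}
\heat u=-f(u)+h(t)+\eps\xi,\qquad f(u)=u^3+g(u),
\end{equation}
on $\R_t\times\R_x$. Here $\xi$ is space-time white noise, $g$ is smooth and compactly supported, and $h$ is a bounded external field which takes the same value at every point in space.

\medskip

Moinat and Weber \cite{MW} showed that solutions of such equations obey, inside any space-time cylinder, a bound which does not depend on their values on its boundary. Together with the comparison principle this produces a largest and a smallest solution $u^+\geq u^-$ on all of space-time. The bound says that the \emph{size} of a solution is decided locally. It leaves open whether its \emph{value} is, that is, whether $u^+=u^-$. This is the question of phase transitions for \eqref{eq}.

\medskip

On the line one expects $u^+=u^-$. The boundary of a droplet consists of two points whatever its size, so nothing makes large droplets of both phases shrink. The known results support this. For constant $h$ the equation is reversible for a $P(\phi)_1$ measure \cite{Iwata}, and these measures have no phase transition; see \cite{BDV} for the relation between uniqueness of Gibbs measures and of invariant measures on the line. Without reversibility, ergodicity is known under a dissipativity condition \cite{SZZ}. For order preserving nearest neighbour spin systems on $\Z$ with positive rates, the closest discrete relatives of \eqref{eq}, ergodicity is a theorem of Gray \cite{Gray82}.

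\medskip

Our main result, Theorem~\ref{main}, shows that this expectation is wrong. There is a function $g$ such that for every small $\eps>0$ and a suitable stationary ergodic field $h$,
\begin{equation}\label{premain}
\P\big(u^+(t,x)-u^-(t,x)\geq 19\big)\geq 1-\frac{C}{|\log\eps|^2}.
\end{equation}
The field is independent of $\xi$, so there is no feedback from the solution. It vanishes except for a fraction $C|\log \eps|^{-2}$ of the time.

\medskip

Two mechanisms for storing a bit in a noisy one-dimensional medium are classical. Tsirelson \cite{Ts} arranges several local rules in a prescribed hierarchical pattern in space and time. G\'acs \cite{Gacs86,Gacs01}, in his refutation of the positive rates conjecture, uses a non-monotone automaton with a very large alphabet which builds and repairs such a pattern by itself. See \cite{Gray01} for an exposition and \cite{GM} for recent work on the conjecture for simple systems. Neither construction applies to \eqref{eq}. The field cannot single out any place, the state at each point is one real number, and the evolution preserves order. Without noise, a monotone profile would stay monotone whatever $h$ is. To our knowledge, Theorem~\ref{main} is the first phase transition for a local scalar parabolic equation on the line which is translation invariant and driven by additive space-time white noise.

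\medskip

As in \cite{Ts,Gacs86}, we build a sequence of devices, which we call machines, each made from the previous one and failing with roughly the square of its probability. The non-linearity has $21$ wells, called levels. Pulses of the field can relabel the levels and move the fronts between them. Such operations suffice to erase small droplets of both signs without enlarging those which appear in the meantime, provided that two levels are available as work space. Two obstacles prevent a direct iteration, and their removal is the new part of this work.

First, each round of error correction uses up levels. We regain them by letting the noise turn a level into a random mixture of its two neighbours. The level is then free for other use, and its position can later be recovered from the mixture.

Second, errors displace fronts, and by translation invariance nothing pulls a front back. The resulting drift would soon dominate the intended motion, which is slower at each scale. We therefore cancel the mean drift anew at every scale. This requires showing that fronts can be kept narrow and that their mean motion does not depend on the microscopic state.

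\medskip

The function $g$ is designed for the purpose, and $h$ is tuned to $\eps$ and has structure on all time scales. We do not know whether a periodic or quasi-periodic field can have the same effect, or whether $f(u)=u^3-u$ is possible. Ergodicity of autonomous scalar equations with general non-degenerate multiplicative noise is not decided here either.

\medskip

The article is organised as follows. Section~\ref{sec:ideal} explains the removal of droplets in a purely combinatorial setting. Section~\ref{sec:main} contains the main result and the analytic estimates that we need. In Section~\ref{sec:machines} we define machines, state the induction and carry out its first step. The two halves of the induction step occupy Sections~\ref{sec:correction} and~\ref{sec:calibration}. The main result is deduced in Section~\ref{sec:invariant}, and the analytic estimates are proved in Appendix~\ref{app}.

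\section{The combinatorial case}\label{sec:ideal}

Throughout the article $n=20$. Lengths are rounded to integers without comment. For $E\subset\Z$, let $E^{+r}$ be the set of integers within distance $r$ of $E$, and let $E^{-r}$ be the set of those whose $r$-neighbourhood lies in $E$. These are the \emph{dilation} and the \emph{erosion} of $E$.

A \emph{list} is a nested sequence $E=(E_1\supset\dots\supset E_k)$ of subsets of $\Z$, to be thought of as the super-level sets of a profile. Lists are dilated and eroded set by set. Define
\begin{align*}
\DD_m^{+r}&:\quad E_i\mapsto E_i\cup E_m^{+r}\ \text{ for } i\leq m,\\
\DD_m^{-r}&:\quad E_i\mapsto E_i\cap E_m^{-r}\ \text{ for } i\geq m,
\end{align*}
the remaining sets being unchanged. Fix a unit of length $l$. An \emph{instruction} is the duplication of one set, the deletion of one set, or one of the maps $\DD_m^{\pm l}$. A \emph{word} is a sequence of instructions which starts and ends with a list of $n$ sets and passes only through lists of $n$, $n+1$ or $n+2$ sets. Any composition $\Phi$ of these maps is increasing and commutes with translations, so that
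\begin{equation}\label{commute}
\Phi(E^{-e})\subset\Phi(E)^{-e},\qquad \Phi(E)^{+e}\subset\Phi(E^{+e}).
\end{equation}
The \emph{dual} of an operation or statement is obtained by taking complements and reversing the order of the list.

\medskip

The \emph{blocked dilation} of $E_j$ consists of four instructions: duplicate $E_{j-1}$, apply $\DD^{-l}$ to the inner copy, delete this copy, and apply $\DD_j^{+l}$. It leaves $E_1,\dots,E_{j-1}$ unchanged and maps
\begin{equation}\label{blocked}
E_j\mapsto (E_j\cap E_{j-1}^{-l})^{+l},\qquad E_i\mapsto E_i\cap E_{j-1}^{-l}\quad (i>j).
\end{equation}
For $j=1$ it is just $\DD_1^{+l}$. The \emph{blocked erosion} is the dual operation. It maps $E_j$ to $(E_j\cup E_{j+1}^{+l})^{-l}$, can only enlarge the sets before $E_j$, and leaves those after $E_j$ unchanged.

Let $r\geq 100nl$ be a multiple of $l$. To \emph{close} $E_j$ we duplicate it, apply $r/l$ blocked dilations and then $r/l$ blocked erosions to the outer copy, and delete the inner copy. \emph{Opening} is the dual operation. The names are those of mathematical morphology \cite{Serra}. The point of blocking is that a hole which appears during the erosion does not grow. The \emph{cleaning word} $\cC_r$ closes $E_1,\dots,E_n$ and then opens $E_n,\dots,E_1$. Related ways of erasing droplets, with intermediate levels or in two successive phases, appear in \cite{GT} and \cite{Fuks}.

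\begin{lem}\label{lem:clean}
Let $I$ be an interval. Assume either that $I\subset E_i$ and $|I|\geq 3r$, or that $I$ consists of two intervals of length at least $3r$ contained in $E_i$ and a gap of length at most $r/2$ between them. Then after $\cC_r$ the $i$-th set contains $I^{-2nl}$. This remains true if points outside $I$ are removed from the sets at any stage. The dual statement also holds.
\end{lem}

\begin{proof}
We first show that an interval $J\subset E_i$ longer than $2r+2l$ loses at most $l$ at each end when one set $E_j$ is closed or opened. For $i<j$ the set $E_i$ does not decrease. For $i>j$ it is only intersected, through \eqref{blocked}, with $X^{-l}$ for a set $X\supset J$. The same is true of the inner copy in a closing, and this copy is contained in the new $E_j$. In an opening with $i=j$, the inner copy contains $J^{-r}$ after the erosions. Since the outer copy contains $J$, the blocked dilations restore $J$.

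Now suppose that $J\subset E_{j-1}$ (no condition if $j=1$) consists of two such intervals $J_1,J_2\subset E_j$ and a gap of length at most $r$, and close $E_j$. After the dilations the outer copy $Y$ contains $J$, and the inner copy $Z$ contains $J_1^{-l}\cup J_2^{-l}$. If $Y\supset J^{-l}$, then $Y\cup Z^{+l}\supset J$. Hence the inclusion $Y\supset J^{-l}$ survives all the blocked erosions.

Applying this for $j=1,\dots,i$ fills the gap, and the $2n$ closings and openings cost at most $2nl$ at each end. Only points of $I$ were used. The dual of $\cC_r$ performs the same openings before the same closings, and the argument applies to it unchanged.
\end{proof}

\section{Setting and main result}\label{sec:main}

Solutions of \eqref{eq} are continuous functions which satisfy the equation in the sense of distributions. For every continuous initial datum there is a unique solution, without any growth condition. It is the limit of solutions on bounded intervals, by Lemma~\ref{lem:spde}(i) below. Solutions are increasing in the initial datum, have the Markov property, and are covariant in law under translations and reflections of space. By the main theorem of \cite{MW}, all moments of $\sup_{|x|\leq1}|u(t,x)|$ are bounded uniformly over $t\geq\frac12$, $\eps\leq1$ and the initial datum.

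We may therefore start from $\pm\infty$ at time $-t$ and let $t\to\infty$. The monotone limits $u^\pm$ solve \eqref{eq} on $\R\times\R$, because differences of solutions solve a heat equation with locally bounded right hand side and so are equicontinuous. Every solution on $\R\times\R$ lies between $u^-$ and $u^+$. If $h$ is a stationary process independent of $\xi$, then $u^\pm$ are stationary in space and time.

\begin{thm}\label{main}
There exist $g\in C_c^\infty(\R)$ and $C,\eps_0>0$ with the following property. For every $\eps\in(0,\eps_0]$ there is a stationary ergodic process $(h(t))_{t\in\R}$, independent of $\xi$, such that
\begin{equation}\label{maineq}
\P\big(u^+(0,0)<n-\tfrac12\big)+\P\big(u^-(0,0)>\tfrac12\big)+\P\big(h(0)\neq0\big)\leq\frac{C}{|\log\eps|^2}.
\end{equation}
The paths of $h$ are smooth, and $h$ and each of its derivatives are bounded by deterministic constants independent of $\eps$.
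\end{thm}

A \emph{program} $P$ is a smooth deterministic field $h$ on a time interval of length $|P|\geq1$, vanishing near the end points. All our programs will be bounded by a constant fixed together with $g$. We write $PP'$ for $P$ followed by $P'$, and $u^P$ for the random profile obtained by running $P$ from the profile $u$. Unless stated otherwise, solutions which appear in the same formula are driven by the same noise. Constants $C$ depend only on $g$.

\begin{lem}\label{lem:spde}
There is $c_*=c_*(g)\geq10$ such that the following holds for $\eps\leq1$, every program $P$ and every $L\geq c_*|P|$.
\begin{enumerate}
\item[(i)] Let $u,v$ solve \eqref{eq} on $(0,t]\times(-X,X)$ and let $|x|\leq X-1$. Then $|u-v|(s,x)\leq C$ for $s\geq\frac12$. If $u\leq v$ on $(-X,X)$ at time $0$, then $(u-v)(s,x)\leq Ce^{c_*s/2-X+|x|}$ for all $s\leq t$.
\item[(ii)] Let $x_1,\dots,x_k$ have mutual distances at least $7L$. Let $\Theta_i$ be measurable functions of the restriction to $[x_i-L,x_i+L]$, with values in $[0,1]$. If $u_i=u$ on $[x_i-3L,x_i+3L]$, then
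\[
\Big|\E\prod_i\Theta_i(u^P)-\prod_i\E\Theta_i(u_i^P)\Big|\leq Ck\eps^{-1}e^{-L}.
\]
\item[(iii)] If $u-v$ has compact support and $\|u-v\|_{L^1}\leq\eps$, then for any measurable $\Theta$ with $\Theta(v^P)$ square integrable,
\[
|\E\Theta(u^P)-\E\Theta(v^P)|\leq C\eps^{-1}\|u-v\|_{L^1}\operatorname{Var}\big(\Theta(v^P)\big)^{1/2}.
\]
\item[(iv)] If $\Theta$ takes values in $[0,1]$ and depends on the restriction to $[-L,L]$, then
\[
|\E\Theta(u^P)-\E\Theta(v^P)|\leq C\eps^{-1}\big(\|u-v\|_{L^1(-4L,4L)}+e^{-L}\big).
\]
With $(u-v)_+$ in place of $u-v$, the right hand side bounds $\E(u^P-v^P)_+(0)$. It also bounds $\E\Theta(u^P)-\E\Theta(v^P)$ if $\Theta$ is increasing.
\end{enumerate}
\end{lem}

The lemma remains true if $c_*$ is increased. Outside Section~\ref{sec:base}, the induction uses nothing else about the equation beyond the general properties listed above.

\section{Machines}\label{sec:machines}

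\subsection{Definition and statement of the induction}

A machine reads a profile through a lower and an upper estimate $a\leq b$ of its level. We write $a,b$ for these read-outs before a program is run and $a',b'$ afterwards. The corresponding lists are $A_j=\{a\geq j\}$ and $B_j=\{b\geq j\}$ for $1\leq j\leq n$, and $A_0=\Z$.

\begin{defn}\label{def:machine}
A \emph{machine} with speed $\sigma$, precision $\rho$, error $p$, lengths $R\leq T$ and pushing constant $\kappa$ consists of the following objects. Each implication must hold for every initial profile, with the conclusion failing with probability at most $p$.

\smallskip\noindent
(M0) \emph{Read-outs.} Increasing measurable maps $a\leq b$ from $C(\R)$ to $\{0,\dots,n\}^\Z$ which commute with integer translations and with reflection. Their values at $0$ depend on the restriction to $[-R,R]$. For the constant profile $j\in\{0,\dots,n\}$ we have $a=b=j$.

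\smallskip\noindent
(M1) \emph{Moves.} Lengths $\ell\in[\sigma R,R/4]$ and $\delta\leq\rho R$, and programs $M^0$ and $M_m^\pm$, $1\leq m\leq n$, of duration at most $R/c_*$, with $|M^0|\geq\sigma R$. Set $d_j=0$ for $M^0$ and $d_j=\pm\ell\mathbf 1_{j=m}$ for $M_m^\pm$. For $1\leq j\leq n$,
\begin{align*}
a\geq j-1\text{ on }[-R,R],\quad a\geq j\text{ on }[-R,\delta-d_j]\quad&\Rightarrow\quad a'(0)\geq j,\\
b\leq j\text{ on }[-R,R],\quad b\leq j-1\text{ on }[-\delta-d_j,R]\quad&\Rightarrow\quad b'(0)\leq j-1.
\end{align*}
Moreover, a moving front pushes the others:
\begin{align*}
\text{for }M_m^+,\qquad a\geq m\text{ on }[-R,-\kappa\ell]\quad&\Rightarrow\quad a'(0)\geq m,\\
\text{for }M_m^-,\qquad b\leq m-1\text{ on }[\kappa\ell,R]\quad&\Rightarrow\quad b'(0)\leq m-1.
\end{align*}

The remaining programs have duration at most $T/c_*$. Such a program \emph{acts between} $\pi^-$ and $\pi^+$ if for all $j$,
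\[
a\geq j\text{ on }[-T,T]\Rightarrow a'(0)\geq\pi^-(j),\qquad b\leq j\text{ on }[-T,T]\Rightarrow b'(0)\leq\pi^+(j).
\]
It \emph{acts as} $\pi$ if $\pi^\pm=\pi$, and it is \emph{neutral} if it acts as the identity.

\smallskip\noindent
(M2) \emph{Switches.} For each non-decreasing map $\pi$ of $\{0,\dots,n\}$ into itself, a program which acts as $\pi$. Let $\pi_m$ send $m$ to $m-1$ and fix the other levels. For each $m\geq1$ there are also programs $I_m^\theta$, $\theta\in[0,1]$, acting between $\pi_m$ and the identity, such that $I_m^0$ acts as $\pi_m$ and $I_m^1$ is neutral. They depend on $\theta$ only through an initial segment $J^\theta$, and $\sup_x|u^{J^\theta}-u^{J^{\theta'}}|\leq C|\theta-\theta'|$ for all $u$.

\smallskip\noindent
(M3) \emph{Tests.} Neutral programs $\Pi_m^\pm$, $1\leq m\leq n$, such that for every $u$ at least one of the following holds:
\[
\P\big(a(u^{\Pi_m^+})\geq m\text{ on }[-R,R]\big)\geq1-p,\qquad
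\P\big(b(u^{\Pi_m^-})\leq m-1\text{ on }[-R,R]\big)\geq1-p.
\]
Given $u$ and $m$, a site $x$ has \emph{type} $+$ if the first statement holds around $x$, and type $-$ otherwise.

\smallskip\noindent
(M4) \emph{Forgetting.} A neutral program $F$ such that, for $x\in[0,1]$ and each constant profile $j\in\{0,\dots,n\}$, we have $\E(j^F-u^F)_+(x)\leq p$ whenever $a\geq j$ on $[-T,T]$, and $\E(u^F-j^F)_+(x)\leq p$ whenever $b\leq j$ on $[-T,T]$.
\end{defn}

These requirements are invariant under reversing the order of the levels. When a bound on $a'$ and a bound on $b'$ have dual proofs, we give only one.

The \emph{leak} of a machine is the sum of three time averages over the duration of $M^0$. The first is that of $\mathbf 1_{h(t)\neq0}$. The second is that of $\P(u(t,0)<n-\frac12)$, maximised over initial profiles with $a=n$ on $[-R,R]$. The third is that of $\P(u(t,0)>\frac12)$, maximised over those with $b=0$ on $[-R,R]$.

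\medskip

The induction has two exponents $\beta,\gamma\geq1$ and one running parameter $S\geq|\log\eps|^2$. An \emph{$S$-machine} is a machine with
\begin{equation}\label{Smachine}
\sigma=S^{-\beta},\qquad \rho=S^{-\gamma},\qquad p=e^{-S},\qquad S^2\leq R\leq T\leq e^{\sqrt S},
\end{equation}
and with the pushing constant $\kappa=\kappa(g)\in(0,\frac12]$ found in Section~\ref{sec:base}. We always take $\gamma$ large depending on $\beta$, and $S$ large depending on both. The letter $Q$ stands for a power of $S$ whose exponent depends on $\beta$ but \emph{not} on $\gamma$. Thus $Q\rho$ is as small a power of $S$ as we wish. Constants $C_*$ may depend on $g,\beta,\gamma$. All of $C,Q,C_*$ may change from line to line.

\begin{prop}\label{prop:base}
There is $g\in C_c^\infty(\R)$ such that for all $\beta,\gamma$ and all small $\eps$ there is an $S$-machine with $S=|\log\eps|^2$ and leak at most $1/S$.
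\end{prop}

\begin{prop}\label{prop:correction}
From an $S$-machine one can build a machine with speed $S^{-\beta}/C$, precision $QS^{-\gamma}$, error $e^{C_*\sqrt S-2S}$ and pushing constant $\frac9{10}$. Its lengths lie in $[R,S^{C_*}T]$, and the leak increases by at most $C/S$.
\end{prop}

\begin{prop}\label{prop:calibration}
From the machine of Proposition~\ref{prop:correction} one can build a machine with speed $S^{-\beta}/C$, precision $QS^{-2\gamma}$, error $e^{C_*\sqrt S-2S}$ and pushing constant $\frac12$. Its lengths lie in $[S^3,S^{C_*}T]$, and the leak increases by at most $C/S$.
\end{prop}

In both cases the new programs are concatenations of the old ones.

\subsection{Proof of Proposition~\ref{prop:base}}\label{sec:base}\

\step{1}{The non-linearity}
We define finitely many smooth functions on $[-1,n+1]$. Let $\phi_0(v)=-\sin(2\pi v)$ on $[-\frac14,n+\frac14]$, extended so as to be positive to the left and negative to the right. Choose $\psi\geq0$ supported in $(\frac14,\frac34)$ such that the only zero of $\phi_0+\psi$ in $(0,1)$ is a simple zero at $0.3$. Set
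\[
\phi_m^+=K\big(\phi_0+\psi(\cdot-m+1)\big),\qquad \phi_m^-=K\big(\phi_0-\psi(m-\cdot)\big),
\]
where the large number $K$ is chosen in Step 5 in terms of $\phi_0$ and $\psi$ only. For $m\geq1$, let $\chi_m^-$ be negative on $(m-\frac34,m+\frac14)$ and equal to $\phi_0$ elsewhere. For $m<n$, let $\chi_m^+$ be positive on $(m-\frac14,m+\frac34)$ and equal to $\phi_0$ elsewhere.

Enumerate these functions as $\phi_0,\phi_1,\dots$. Put $k_i=2ni$ and $c_i=3i\max_j\|\phi_j\|_\infty$, and define
\[
f(k_i+v)=c_i-\phi_i(v),\qquad v\in[-1,n+1].
\]
Extend $f$ smoothly with values in $(c_i,c_{i+1})$ between consecutive windows, with negative values before the first, with values above all $c_i$ after the last, and with $f(u)=u^3$ for large $|u|$. Then $c_i-f(k_i+v)$ is positive for all $v<0$ and negative for all $v>n$.

A \emph{rest} is a period with $h=0$. A \emph{pulse} of type $\phi_i$ is a field $h=k'+c$, where $(k,c)$ goes from $(0,0)$ to $(k_i,c_i)$ in a short fixed time, stays there for some time, and returns in the same way. The function $v=u-k$ then solves $\heat v=\phi_i(v)+\eps\xi$ during the pulse. If the two transitions are short enough, they change bounded constant sub- and supersolutions, and the Lipschitz profiles of Step 5, by at most $\frac1{100}$. Each program below begins and ends with a rest of fixed large length. In the absence of noise, such a rest brings every profile into $[-\frac1{100},n+\frac1{100}]$.

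\step{2}{Read-outs and removal of the noise}
Let $a(x)$ be the largest $j\in\{0,\dots,n\}$ with $u\geq j-\frac1{10}$ on $[x-1,x+1]$, or $0$ if there is none. Let $b(x)$ be the smallest $j$ with $u\leq j+\frac1{10}$ there, or $n$ if there is none. This gives (M0). Take $R=S^{\gamma+2}$ and $T=CR$.

By Lemma~\ref{lem:spde}(i) we may switch off the noise outside $[-2T,2T]$, and change the initial datum outside the interval on which a hypothesis is made, at the cost of an error $Ce^{-R/3}$ near the origin. Let $z$ solve $\heat z=\eps\xi$ from zero with this truncated noise. As $T$ is a power of $|\log\eps|$, Gaussian tail bounds give $|z|\leq\sqrt\eps$ up to time $T$, with probability at least $1-e^{-2S}$. We work on this event. Since $f'$ is bounded below, $u$ is within $C\sqrt\eps$ of the noiseless solution for bounded times. After the first rest, $u-k-z$ solves the noiseless equation up to a source of size $C\sqrt\eps$.

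\step{3}{Moves}
Let $M^0$ be a rest and let $M_m^\pm$ use a pulse of type $\phi_m^\pm$, all of total duration $R/c_*$. On each interval $[j-1,j]$ these non-linearities are bistable with simple zeros. The speed of the travelling wave is $\pm c\neq0$ for $\phi_j^\pm$, and zero in all other cases. Adding a constant of size $C\sqrt\eps$ changes it by $O(\sqrt\eps)$. By the sub- and supersolutions of Fife and McLeod \cite{FM}, a solution which starts above, or below, a step between the basins of the two stable zeros stays above, or below, a bounded shift of the wave, up to an exponentially decaying error. This gives the first two implications in (M1), with $\ell=cR/c_*$ and $\delta=C(1+\sqrt\eps R)\leq S^{-\gamma}R$. We take $c_*\geq4c$.

For pushing, note that $\int_y^m\phi_m^+>0$ for all $y\in[-1,m)$. Fix $\mu\in(m-\frac1{100},m)$ with $\int_y^\mu\phi_m^+>0$ for all $y\in[-1,\mu)$. Consider
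\[
U''+c'U'+\phi_m^+(U)-c'=0,\qquad U(0)=\mu,\quad U'(0)=0.
\]
For $c'=0$, conservation of energy shows that $U$ decreases to $-\frac14$ in finite time and arrives with non-zero slope. The same then holds for small $c'>0$. Extend $U$ by the constants $\mu$ to the left and $-\frac14$ to the right. For every $x_0\geq0$,
\begin{equation}\label{bump}
U(|x|-x_0-c't)
\end{equation}
is a subsolution, even in the presence of a source of size $C\sqrt\eps$. On a long interval where $a\geq m$, the solution exceeds $\mu$ after a bounded time, except within bounded distance of the ends. This proves the pushing property with some $\kappa(g)>0$. The case of $M_m^-$ is dual.

\step{4}{Switches and forgetting}
By comparison with the ODE, a pulse of type $\chi_m^\pm$ and of fixed large length $t_1$ sends level $m$ to $m\pm1$ and preserves the others. Every non-decreasing $\pi$ is a composition of such maps: first lower the levels with $\pi(j)<j$ in increasing order, then raise the others in decreasing order.

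For $I_m^\theta=J^\theta$ use a pulse of type $\chi_m^-$ and length $(1-\theta)t_1$, and lengthen the final rest by $\theta t_1$. Two of these fields differ by $C|\theta-\theta'|$ in $L^1$. As $f'$ is bounded below, the solutions differ by at most $C|\theta-\theta'|$.

Let $F$ be a rest of length $CS$. If $a\geq j$, the solution from $u$ is above $j-\frac15$ after a bounded time, while the solution from $j$ stays within $\frac15$ of $j$. Since $\phi_0'\leq-1$ on $[j-\frac15,j+\frac15]$, the excess of the second over the first decays like $e^{-t}$. On the exceptional event it is bounded by Lemma~\ref{lem:spde}(i). This gives (M4).

\step{5}{Tests}
Let $\Pi_m^\pm$ use a pulse of type $\phi_m^\pm$ and length $CR$. After the initial rest, the noiseless solution has a Lipschitz constant which depends only on $\phi_0$. Hence, on a fixed small neighbourhood of $0$, it is either at least $m-0.6$ or at most $m-0.4$.

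In the first case it exceeds the unstable zero $m-0.7$ of $\phi_m^+$ by a fixed amount. In the variables $(Kt,\sqrt Kx)$ this holds on an interval of length proportional to $\sqrt K$. For $K$ large the solution therefore comes to lie above \eqref{bump} with $x_0=t=0$, and level $m$ then spreads over $[-R,R]$. The second case is dual. This proves (M3).

Finally, $h=0$ during $M^0$, and on the event of Step 2 the levels $0$ and $n$ are kept within $\frac15$ throughout. The leak is thus at most $2e^{-2S}$. \qed

\section{Error correction}\label{sec:correction}

In this section we fix an $S$-machine and prove Proposition~\ref{prop:correction}. All lengths and durations will be at most $S^{C_*}T$. A quantity is \emph{negligible} if it is at most $e^{C_*\sqrt S}p$. Union bounds over sites and times preserve negligibility, and so does multiplication by $\eps^{-1}\leq e^{\sqrt S}$. The terms $e^{-L}$ in Lemma~\ref{lem:spde} will be at most $e^{-S^2}$.

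The \emph{range} of a concatenation is the sum of $R$ for each move and $T$ for each other program. It is at least $c_*$ times the duration. A concatenation of moves and neutral programs is neutral, with its range in place of $T$ and with negligible error. In Lemmas~\ref{lem:repeat}--\ref{lem:mix}, each conclusion is asserted at any given site, for any initial profile, outside an event of negligible probability.

\subsection{Carrying out the instructions}

\begin{lem}\label{lem:repeat}
Let $e=N\delta+(n+1)R$. The program $(M^0)^N$ satisfies $A^{-e}\subset A'$ and $B'\subset B^{+e}$. The program $(M_m^+)^N$ satisfies
\begin{gather}
\DD_m^{+\kappa N\ell}(A^{-e})\subset A',\qquad B'\subset\DD_m^{+N\ell}(B^{+e}),\label{rep1}\\
\big(A_m^{-e}\cap A_{m-1}^{-N\ell-e}\big)^{+N\ell}\subset A'_m.\label{rep2}
\end{gather}
The dual bounds hold for $(M_m^-)^N$.
\end{lem}

\begin{proof}
We apply (M1) and its mirror image to concentric intervals whose radii differ by at least $R$, and use induction on the number $t$ of moves made.

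If the centre lies in $A_j^{-e}$, then for $i\leq j$ we have $a\geq i$ within radius $(N-t)\delta+(j-i+1)R$. If it lies in $A_m^{-e}$, pushing gives $a\geq m$ within radius $R+t\kappa\ell$. This is the first part of \eqref{rep1}.

If the centre lies outside the $j$-th set of $\DD_m^{+N\ell}(B^{+e})$, then for $i\geq j$ we have $b\leq i-1$ within radius $(N-t)(\delta+\ell\mathbf 1_{i\geq m\geq j})+(i-j+1)R$. This is the second part. The case of $M^0$ is the same without $\ell$.

For \eqref{rep2}, keep $a\geq i$ within radius $N\ell+(N-t)\delta+(m-i+1)R$ for $i<m$, and $a\geq m$ within radius $R+N\delta+t(\ell-\delta)$.
\end{proof}

The two bounds in \eqref{rep1} differ by the factor $\kappa$. One spare set removes this discrepancy. When we say that $k$ sets are in use, we consider only the first $k$ sets of $A$ and $B$. By (M2), a set can be deleted, or duplicated if $k<n$, up to an erosion of $A$ and a dilation of $B$ by $T$.

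\begin{lem}\label{lem:exact}
Suppose that at most $n-1$ sets are in use, and let $r\geq T/\rho^2$. For each choice of sign there is a program of range at most $Cr/\sigma$ such that, with $e=C\rho r/\sigma$,
\[
\DD_m^{\pm r}(A^{-e})\subset A',\qquad B'\subset\DD_m^{\pm r}(B^{+e}).
\]
\end{lem}

\begin{proof}
By duality we take the sign $+$. Let $N=\lceil T/(\rho R)\rceil$ and $r_0=N\ell$, so that $N\delta\leq2T$ and $\sigma T/\rho\leq r_0\leq T/\rho$. In one round we duplicate the $m$-th set, move the outer copy by $(M_m^+)^{\lceil2N/\kappa\rceil}$, delete it, and run $(M_m^+)^N$.

Up to errors $CT$, the first three operations leave the sets $m,m+1,\dots$ in place. They add to the earlier sets a neighbourhood of the $m$-th one, of radius between $2r_0$ and $Cr_0$. By \eqref{rep2} the last operation therefore dilates the $m$-th set by the full amount $r_0$. So the round gives $\DD_m^{+r_0}(A^{-CT})\subset A'$.

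After $k=\lfloor r/r_0\rfloor$ rounds, \eqref{commute} and \eqref{rep1} give
\[
\DD_m^{+kr_0}(A^{-CkT})\subset A',\qquad B'\subset\DD_m^{+(k+C)r_0}(B^{+CkT}).
\]
Both $r_0$ and $kT$ are at most $\rho r/\sigma$.
\end{proof}

\subsection{Random mixtures}

Set $\lambda=T/\rho^2$. The next lemma breaks one level up into large patches of two kinds. It is here that the noise is put to use.

\begin{lem}\label{lem:mix}
There are $W\in[\lambda,Q\lambda]$ and programs $Z_m$ of range at most $W$ such that:
\begin{enumerate}
\item[(i)] $A_j^{-\lambda/S}\subset A_j'$ for $j\neq m$, and $B'\subset\DD_m^{+W}(B^{+\lambda/S})$;
\item[(ii)] if $a\geq m$ on $[-W,W]$, then $a'\geq m$ on some subinterval of radius $\lambda$;
\item[(iii)] if $b\leq m$ on $[-W,W]$, then $b'\leq m-1$ on some subinterval of radius $\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $k=\lceil S\rceil$ and $N=\lceil2\lambda/(\kappa\ell)\rceil$. For $\theta\in[0,1]$ and signs $s_1,\dots,s_k$ consider
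\[
Z=F\,I_m^\theta\;\Pi_m^{s_1}(M_m^+)^N\cdots\Pi_m^{s_k}(M_m^+)^N .
\]
Property (i) holds for all choices, by Lemma~\ref{lem:repeat} and because $Ck(T+N\delta)\leq Q\rho\lambda\leq\lambda/S$. Let $L=CS\lambda/\sigma$ exceed the range of $Z$ by $2\lambda$.

We first run $Z$ from the constant profile $m$. Let $H_i$ be the interval of radius $(k-i)(T+NR)+\lambda$ around $0$. After the $i$-th round consider the events
\begin{align*}
\mathcal A_i&=\{a\geq m\text{ on an interval of radius $\lambda$ with centre in }H_0\},\\
\mathcal B_i&=\{b\leq m-1\text{ on }H_i\}.
\end{align*}
Up to negligible probability, $\mathcal B_i$ implies $\mathcal B_{i+1}$ by neutrality. Likewise $\mathcal A_i$ implies $\mathcal A_{i+1}$, since the interval loses $T$ and then gains $2\lambda$.

Condition on the profile after round $i$. If some site of $H_i$ has type $+$, then $s_{i+1}=+$ produces $\mathcal A_{i+1}$. If all have type $-$, then $s_{i+1}=-$ produces $\mathcal B_{i+1}$. Let $q(\theta)$ be the probability that neither $\mathcal A_k$ nor $\mathcal B_k$ occurs. It follows that the average of $q(\theta)$ over all sign sequences is at most $2^{-k}$ plus a negligible term. We fix signs for which $\int_0^1q(\theta)\,d\theta\leq e^{-S/2}$.

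By (M2) and Lemma~\ref{lem:spde}(iv), changing $\theta$ to $\theta'$ changes $q$ and $\P(\mathcal B_k)$ by at most $e^{C_*\sqrt S}|\theta-\theta'|$ plus a negligible term. Hence $q(\theta)\leq0.1$ for \emph{every} $\theta$. Moreover, $\P(\mathcal B_k)$ is close to $1$ at $\theta=0$ and close to $0$ at $\theta=1$. We can therefore fix $\theta$ with $\P(\mathcal B_k)\in[0.4,0.5]$, and then $\P(\mathcal A_k)\geq0.4$. This defines $Z_m$.

The event $\mathcal A_k$ is increasing and $\mathcal B_k$ is decreasing. Apply (M4) to the initial $F$, and Lemma~\ref{lem:spde}(iv) to the remainder of the program. We obtain $\P(\mathcal A_k)\geq\frac13$ for every initial profile with $a\geq m$ on $[-5L,5L]$, and $\P(\mathcal B_k)\geq\frac13$ for every initial profile with $b\leq m$ there.

Finally take $W=30kL$ and consider $3k$ translates of these events by multiples of $7L$. By Lemma~\ref{lem:spde}(ii), the probability that all of them fail is at most $(\frac23)^{3k}\leq p$ plus a negligible term.
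\end{proof}

\subsection{Words}

We now fix the unit of Section~\ref{sec:ideal} as $l=\sigma\lambda/(S\rho)$. Then $W\leq Q\rho l$, and for $r=l$ the loss in Lemma~\ref{lem:exact} is $C\lambda/S$. Let $T_1=Cl/\sigma$ with $C$ large.

A \emph{step} is a program from (M2)--(M4) or from Lemmas~\ref{lem:repeat}--\ref{lem:mix} whose range is at most $T_1$. In a concatenation of steps, a \emph{fault} is a step together with a site at which one of its conclusions about the read-outs fails. For a test this includes the conclusion which belongs to the type of the site. We only count sites in a window of size $S^{C_*}T$ large enough to contain everything that is used. We say that there is \emph{at most one fault} if all faults belong to the same step and lie within distance $7T_1$ of each other.

Given the past, each fault has negligible probability. Using the Markov property for faults in different steps, and Lemma~\ref{lem:spde}(ii) for distant faults in the same step, we obtain
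\begin{equation}\label{onefault}
\P(\text{more than one fault})\leq e^{C_*\sqrt S}p^2.
\end{equation}
The next two lemmas are deterministic consequences of the definition of a fault.

\begin{lem}\label{lem:word}
For every word of $k\geq1$ instructions there is a concatenation of at most $Ck$ steps with the following property. The list $A'$ contains the list obtained from $A$ by applying the word, eroding all sets by $CW$ before and after each instruction, and removing an interval of length $CT_1$ around each fault at the corresponding stage. The dual statement holds for $B'$.
\end{lem}

The content of the lemma is that words may involve $n+2$ sets, although the machine has only $n$ and Lemma~\ref{lem:exact} needs one of them to be free.

\begin{proof}
We group the sets of a list $V$ into consecutive blocks of one or two sets, and let the $i$-th set of the machine hold the $i$-th block. We say that $A$ \emph{stores} $V$ with radius $\mu$ if:
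\begin{itemize}
\item for a block $\{j\}$ we have $V_j\subset A_i$;
\item for a block $\{j,j+1\}$ we have $V_{j+1}\subset A_i$, and for each $x\in V_j$ the set $A_i\cap[x-W,x+W]$ contains an interval of radius $\mu$.
\end{itemize}
Dually, $B$ stores a list $\bar V$ if $B_i\subset\bar V_j$ for both kinds of block and if, for a pair and each $x\notin\bar V_{j+1}$, the set $[x-W,x+W]\setminus B_i$ contains an interval of radius $\mu$. Initially all blocks are singletons, $V=A$ and $\bar V=B$. We use three operations.

\emph{Merging} the singletons $\{j\},\{j+1\}$ held in the sets $i,i+1$. Run $Z_i$ and delete the set $i+1$. By Lemma~\ref{lem:mix}, the new $i$-th set stores the pair with radius $\lambda$, after $V$ has been eroded and $\bar V$ dilated by $CW$.

\emph{Splitting} a pair $\{j,j+1\}$ held in the set $i$ with radius at least $\lambda/2$. Duplicate this set and run $(M_i^+)^N(M_{i+1}^-)^N$ with $N=\lceil 2W/(\kappa\ell)\rceil$. The loss in Lemma~\ref{lem:repeat} is at most $Q\rho\lambda\leq\lambda/S$. In the outer copy, the intervals of radius $\lambda/2$ grow to cover $V_j$. In the inner copy, the gaps of radius $\lambda/2$ grow to cover the complement of $\bar V_{j+1}$. The two other inclusions hold up to $CW$.

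\emph{Executing} an instruction on a singleton block. Use (M2), or Lemma~\ref{lem:exact} with $r=l$.

Consider the effect of a merge or a split on the other blocks. Their sets change by at most $C\lambda/S$, with two exceptions. Earlier sets may grow within distance $CW$ of $\bar V_j$, and later sets may shrink within distance $CW$ of the complement of $V_{j+1}$. The lists are nested. So after eroding $V$ and dilating $\bar V$ by a larger multiple of $W$, no requirement is affected by these exceptions.

The same reasoning applies to $\DD_j^{+l}$, which enlarges earlier sets only near the new $\bar V_j$. Each point which it adds to an earlier set of $V$ is the centre of an interval of radius $W\geq\lambda$ in the corresponding set of $A'$. The instruction $\DD_j^{-l}$ is dual. Thus each operation preserves both storage relations, at the cost of $CW$ in the lists and $C\lambda/S$ in the radii. A fault spoils them only at points within distance $CT_1$, which we remove from $V$ and add to $\bar V$.

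It remains to schedule the operations. Before each instruction, choose three of the ten pairs $\{1,2\},\dots,\{19,20\}$ which avoid the set to be acted on and the at most six sets currently held in pairs. Merge them, split the old pairs, and execute the instruction. After the last instruction split the remaining pairs. During an execution there are at most $(n+2)-3=n-1$ blocks, and there are never more than $n$. Each pair exists for a bounded number of steps, so its radius stays above $\lambda/2$.
\end{proof}

Let $D$ be the smallest multiple of $l$ above $T_1/\rho$. From now on $\cC_r$ and $\DD_m^{\pm r}=(\DD_m^{\pm l})^{r/l}$ also denote the programs of Lemma~\ref{lem:word}, for multiples $r\leq10^9D$ of $D$. Their range is at most $CD/\sigma$. By \eqref{commute} all erosions can be moved to the beginning of the word, if the intervals removed around faults are enlarged accordingly. The total erosion, the length of these intervals and the loss $2nl$ in Lemma~\ref{lem:clean} are all at most $Q\rho D$. We write $\eta$ for any bound of the form $Q\rho D$, so that $\eta\leq D/100$.

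Say that a profile has \emph{level $i$ on $I$ up to holes of size $d$} if $I\setminus A_i$ is covered by intervals of length $d$ at mutual distances greater than $2000d$. For a multiple $d\leq10^7D$ of $D$ define the \emph{repair program}
\[
\cR_d=\cC_{4d}\,\cC_{4d}\,\cC_{100d}.
\]

\begin{lem}\label{lem:repair}
Run $\cR_d$ from a profile which has level $i$ on $I$ up to holes of size $d$. Allow one additional defect, which is either a further hole of length $d$ or one fault. Then $I^{-1000d}\setminus A_i'$ is empty if there is no fault, and lies within distance $\eta$ of the fault otherwise. If there are neither holes nor faults and $|I|\geq1000d$, then $I^{-\eta}\subset A_i'$. The dual statements hold for $B$.
\end{lem}

\begin{proof}
The last claim follows directly from Lemmas~\ref{lem:clean} and~\ref{lem:word}. For the first, fix $x\in I^{-1000d}$ and consider only the interval of radius $1000d$ around $x$. It meets at most one of the regular holes.

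Suppose that the additional defect is absent, is a hole, or is a fault in the first pass. Remove the defects from the interval and discard the pieces shorter than $16d$. The other pieces survive the first pass. Either all gaps between them are at most $d+\eta$, and the second pass fills them, or there is a single gap of length at most $19d$. The third pass fills such a gap if both neighbouring pieces are longer than $350d$. If one is shorter, the other is long, contains $x$ well in its interior, and survives.

If the fault occurs later, the first pass leaves one interval containing $[x-980d,x+980d]$. A fault in the second pass opens a gap of length $\eta$, which is treated as above. A fault in the third pass affects $x$ only if it lies within distance $\eta$, since otherwise $x$ lies in a fault-free piece longer than $900d$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:correction}}

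We mark the objects of the new machine with a star and write $\cR=\cR_{10D}$. By \eqref{onefault} we may assume in Steps 2--4 that there is at most one fault.

\step{1}{Read-outs}
Let $R_1=SD$. Declare $a^*(x)\geq j$ if the sites of $[x-R_1,x+R_1]$ with $a<j$ lie in one interval of length $D$, and define $b^*$ dually. Two such intervals cannot cover the window, so $a^*\leq b^*$. The rest of (M0) is clear. If $a^*\geq j$ on an interval $I$, then the profile has level $j$ on $I^{+R_1}$ up to holes of size $D$, and these holes are more than $2R_1$ apart.

\step{2}{Moves}
Let $N=\lceil S^2/\rho\rceil$, $\ell^*=ND$ and $R^*=CND/\sigma$, with $C$ large. Choose $N_0$ such that $N_0|M^0|$ is within a factor $2$ of $SD/\sigma$. Define
\[
M_m^{\pm*}=\cR\,(\DD_m^{\pm D}\,\cR)^N,\qquad M^{0*}=\cR\,\big((M^0)^{N_0}\,\cR\big)^{\lfloor N/S\rfloor}.
\]
Their durations are at most $R^*/c_*$, and $|M^{0*}|\geq R^*/C$. We regard $(M^0)^{N_0}$ as a concatenation of steps of range comparable to $T_1$. Since $N_0R\leq QD$ and $R\leq\rho T_1$, its total loss in Lemma~\ref{lem:repeat} is at most $\eta$.

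Assume that $a^*\geq j-1$ on $[-R^*,R^*]$ and $a^*\geq j$ on $[-R^*,y]$, where $|y|\leq2\ell^*$. Up to holes, the profile has level $j-1$ on $[-R^*,R^*]$ and level $j$ on $[-R^*,y+R_1]$. The first repair removes these holes at a cost of $CD$ at each end.

Each subsequent cycle without hole or fault displaces the right end of the second interval by at least its nominal amount, which is $0$ or $\pm D$, minus $\eta$. It moves the other ends inwards by at most $D+\eta$. A fault leaves a hole next to it, whose length is at most $4D$ when the next repair starts. That repair has no fault and removes the hole, at a cost of $CD$ which is incurred only once.

So at the end we have $a'\geq j$ on
\[
[-R^*/2,\;y+R_1+d_j^*-CD-N\eta],
\]
except possibly on one interval of length $D$. This is the first implication in (M1), with $\delta^*=CD+N\eta\leq Q\rho\ell^*$. The second is dual. For $M_m^{+*}$ and $j=m$ the hypothesis on level $j-1$ was not used, so the pushing constant is at least $\frac9{10}$.

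Copies of $M^0$ fill all but a fraction $C/S$ of the duration of $M^{0*}$. If $a^*=n$ on $[-R^*,R^*]$, the argument above shows that each copy starts with $a=n$ on $[-R,R]$, up to negligible probability. The same holds for $b^*=0$. Hence the leak increases by at most $C/S$.

\step{3}{Switches}
Set $T^*=CR^*/\sigma$. Replace each program $P$ of (M2) by $P\cR$. During $P$ the holes grow by at most $2T$, and a fault adds one more. Lemma~\ref{lem:repair} gives (M2) for the new read-outs. The initial segments $J^\theta$ are unchanged.

\step{4}{Tests}
Let $L_1=10^6D$ and $N_1=\lceil l/(\kappa\ell)\rceil$, and define
\[
\Pi_m^{+*}=\Pi_m^+\,\cR\,(\DD_m^{+D}\cR)^{\lceil 5R^*/D\rceil},\qquad
\Pi_m^{-*}=\Pi_m^-(M_m^-)^{N_1}\;\DD_m^{-4L_1}\;\cR_{10L_1}.
\]
We count $\Pi_m^-(M_m^-)^{N_1}$ as a single step. It is neutral with range $T_1$, and it gives $b'\leq m-1$ within distance $l$ of each site of type $-$. The first program is neutral as in Steps 2 and 3. The second is neutral because holes grow to length at most $10L_1$ before the repair.

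Suppose that $[-2R^*,2R^*]$ contains $L_1$ consecutive sites of type $+$. Then $\Pi_m^+$ produces level $m$ on them, apart from a possible fault. As in Step 2, this interval grows until it covers $[-2R^*,2R^*]$, apart from at most one hole of length $D$. This is the first alternative in (M3).

Otherwise, every subinterval of length $L_1$ contains a site of type $-$. Each instruction in $\DD_m^{-4L_1}$ widens the interval with $b\leq m-1$ around such a site by $l-CW\geq l/2$ on both sides. So these intervals come to cover $[-\frac32R^*,\frac32R^*]$, except within distance $5L_1$ of a fault. The final repair yields the second alternative.

\step{5}{Forgetting}
We adapt the squaring argument for attractive systems in \cite{Holley}. The program $G=\cR F\cR$ is neutral for the new read-outs, with error $e^{C_*\sqrt S}p^2$. Let $L=CR_1/\sigma$ exceed $R_1$ plus the range of $GG$. The hypotheses below are understood on intervals of radius $CL\leq T^*$ around $0$, which shrink by a multiple of $L$ with each use of $G$.

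If $b^*(v)\leq j\leq a^*(u)$, then after $\cR$ we have $b(v^{\cR})\leq j\leq a(u^{\cR})$ up to negligible probability. Compare both profiles with the constant $j$ by (M4), and apply Lemma~\ref{lem:spde}(iv) to the last repair. This shows that
\begin{equation}\label{forget1}
\E(v^G-u^G)_+(x)\ \text{ is negligible whenever }\ b^*(v)\leq j\leq a^*(u).
\end{equation}

Set $F^*=GGG$. Let $a^*(u)\geq j$, and let $u_i,v_i$ be the solutions from $u$ and from $j$ after $i$ copies of $G$. Outside an event of probability $e^{C_*\sqrt S}p^2$ we have $a^*(v_i)=b^*(v_i)=j\leq a^*(u_i)$ for $i=1,2$. By Lemma~\ref{lem:spde}(i), this event contributes only $e^{C_*\sqrt S}p^2$ to $\E(v_3-u_3)_+(x)$.

Put $Y=\|(v_1-u_1)_+\|_{L^1(-4L,4L)}$, which has negligible mean, and condition on $u_1,v_1$. The event $Y>\eps$ has negligible probability, and on it the conditional mean of $(v_3-u_3)_+(x)$ is negligible by \eqref{forget1}. Its contribution is therefore at most $e^{C_*\sqrt S}p^2$.

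If $Y\leq\eps$, let $w=v_1-\chi\,(v_1-u_1)_+$, with a cut-off $\chi$ supported in $(-4L,4L)$ and equal to $1$ on $[-3L,3L]$. Let $\Theta(y)=\E\, y^G(x)$. By Lemma~\ref{lem:spde}(i) and (iii), the conditional mean of $(v_3-u_3)_+(x)$ is at most
\[
\E\Theta(v_1^G)-\E\Theta(w^G)+Ce^{-L}\leq C\eps^{-1}Y\operatorname{Var}\big(\Theta(v_1^G)\big)^{1/2}+Ce^{-L}.
\]
The difference $|\Theta(y)-\Theta(j)|$ is always bounded by $C$. By \eqref{forget1} it is negligible when $a^*(y)=b^*(y)=j$. Hence the variance is at most $e^{C_*\sqrt S}p^2$. Taking expectations gives $\E(v_3-u_3)_+(x)\leq e^{C_*\sqrt S}p^2$. This and its dual prove (M4). \qed

\section{Calibration}\label{sec:calibration}

We now prove Proposition~\ref{prop:calibration}. In this section all notation, including the word negligible, refers to the machine of Proposition~\ref{prop:correction}. Thus $\sigma=S^{-\beta}/C$, $\rho=QS^{-\gamma}$ and $p=e^{C_*\sqrt S-2S}$. We keep its read-outs, its switches and its program $F$.

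Let $N=\lceil T/(\rho^2R)\rceil$ and $\Lambda=NR$. For $1\leq j\leq n$ define the lower and upper edge of the $j$-th front by
\begin{align*}
X_j^-&=\max\{x\leq2\Lambda:\ a\geq j\text{ on }[-2\Lambda,x]\},\\
X_j^+&=\min\{x\geq-2\Lambda:\ b\leq j-1\text{ on }[x,2\Lambda]\},
\end{align*}
where empty intervals are allowed. These are bounded increasing functions of the profile, and $X_j^-<X_j^+$. Let $w_j$ be the piecewise linear profile which equals $j$ on $(-\infty,0]$ and $j-1$ on $[1,\infty)$.

Fix a move $M$ with nominal displacements $d_j$. We construct a program
\[
P=F\,M^N\,P',
\]
where $P'$ is a concatenation of tests and moves of range at most $Q\rho\Lambda\leq\sigma\Lambda/S$. It is chosen by looking at the \emph{laws} of the solutions started from $w_1,\dots,w_n$, so it is deterministic. In Steps 1 and 2, $X_j^\pm$ refers to the solution from $w_j$, and pathwise statements hold up to negligible probability. By neutrality, in a large window this solution has $j-1\leq a\leq b\leq j$, with $a=j$ to the left of $-\frac32\Lambda$ and $b=j-1$ to the right of $\frac32\Lambda$. We may therefore follow its edges with (M1).

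\step{1}{Narrowing the fronts}
After $FM^N$ we have
\begin{equation}\label{rough}
|X_j^\pm-Nd_j|\leq C\rho\Lambda\qquad\text{for all }j.
\end{equation}
Choose $N'$ so that $N'\ell$ is a sufficiently large multiple of $\rho\Lambda$, and set $e=T+2N'\delta+1\leq Q\rho^2\Lambda$. A round for the $j$-th front consists of one of the two programs
\[
\Pi_j^-\qquad\text{or}\qquad\Pi_j^+\,(M_j^+)^{N'}(M_j^-)^{N'}.
\]
Either of them decreases each $X_i^-$ and increases each $X_i^+$ by at most $e$. We will use at most $n\lceil S\rceil$ rounds, so \eqref{rough} persists with $C+1$ in place of $C$.

Condition on the profile before the round, and let $z$ be the rightmost site of type $+$ in $[-2\Lambda,2\Lambda]$. Neutrality of the tests and $a\leq b$ force $X_j^--T\leq z\leq X_j^++T$. The first program brings the upper edge to at most $z+1$. The second creates level $j$ on $[z-R,z+R]$, joins this interval to the one on its left, and moves the resulting front back. It brings the lower edge to at least $z-2N'\delta$. The widths $X_j^+-X_j^-$ after the two programs are therefore bounded by
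\[
z-X_j^-+T+1\qquad\text{and}\qquad X_j^+-z+T+4N'\delta.
\]
These bounds add up to at most the old width plus $2e$. Hence one of the two programs reduces the \emph{mean} width to at most half its old value plus $2e$, and we choose that one. After $\lceil S\rceil$ rounds for each $j$ in turn,
\begin{equation}\label{narrow}
\E(X_j^+-X_j^-)\leq CSe\qquad\text{for all }j.
\end{equation}

\step{2}{Cancelling the drift}
By \eqref{rough} the numbers $x_j=Nd_j-\E X_j^-$ satisfy $|x_j|\leq C\rho\Lambda$. For each $j$ we append $\lfloor|x_j|/\ell\rfloor$ copies of $M_j^+$ or $M_j^-$, according to the sign of $x_j$. The errors $\delta$ of these moves add up to at most $Q\rho^2\Lambda$. This completes $P'$. In view of \eqref{narrow},
\begin{equation}\label{calibrated}
\big|\E X_j^\pm(w_j^P)-Nd_j\big|\leq Q\rho^2\Lambda\qquad\text{for all }j.
\end{equation}

\step{3}{General initial data}
Suppose that $u$ has $a\geq j-1$ on $[-15\Lambda,15\Lambda]$ and $a\geq j$ on $[-15\Lambda,0]$. Let $w=w_j(\cdot+4T)$. Each interval of radius $T$ in $[-15\Lambda,15\Lambda]$ satisfies $b(w)\leq i\leq a(u)$, either with $i=j$ or with $i=j-1$. By (M4), $\E(w^F-u^F)_+\leq2p$ on $[-12\Lambda,12\Lambda]$. Apply Lemma~\ref{lem:spde}(iv) with $L=3\Lambda$ to the program $M^NP'$ and to a normalised version of $X_j^-$. Together with \eqref{calibrated} this yields
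\begin{equation}\label{drift}
\E X_j^-(u^P)\geq Nd_j-Q\rho^2\Lambda.
\end{equation}
The dual bound holds for $X_j^+$.

\step{4}{Concentration}
Let $k=\lceil S^2/\rho^4\rceil$ and define
\[
M^*=P^k,\qquad \ell^*=kN\ell,\qquad R^*=20k\Lambda.
\]
Assume that $a\geq j-1$ on $[-R^*,R^*]$ and $a\geq j$ on $[-R^*,Y_0]$, where $|Y_0|\leq k\Lambda$. Let $Y_{i+1}-Y_i$ be the value of $X_j^-$ after $i+1$ copies of $P$, computed with the origin placed at $Y_i$. By neutrality, the hypothesis of Step 3 holds around each $Y_i$ up to negligible probability. As long as it holds, the increments are bounded by $3\Lambda$ and their conditional means obey \eqref{drift}. The Azuma--Hoeffding inequality gives
\[
Y_k\geq Y_0+kNd_j-Q\rho^2k\Lambda,
\]
outside a further event of probability $e^{-k\rho^4/C}\leq e^{-S^2/C}$. Together with its dual, this proves the first two implications in (M1), with $\delta^*\leq Q\rho^2R^*$ and $\ell^*\geq\sigma R^*/20$.

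Each copy of $P$ pushes by at least $\frac9{10}N\ell-T-\sigma\Lambda/S\geq\frac12N\ell$, so the new pushing constant is $\frac12$. For $M=M^0$ the part $M^N$ lasts at least $\sigma\Lambda$. It therefore fills all but a fraction $C/S$ of $P$, and the bound on the leak follows as before.

Finally we append $\lceil2R^*/\ell\rceil$ copies of the old move $M_m^\pm$ to $\Pi_m^\pm$. This gives (M3) on $[-R^*,R^*]$, with $T^*=CR^*/\sigma$. \qed

\section{Invariant measures}\label{sec:invariant}

\begin{proof}[Proof of Theorem~\ref{main}]
The constant $C$ by which the speed is divided in Propositions~\ref{prop:correction} and~\ref{prop:calibration} depends only on $g$. Choose $\beta$ with $(3/2)^\beta\geq C$. This fixes the exponents in all the factors $Q$, and we then choose $\gamma$ large. For all large $S$, the two propositions turn an $S$-machine into a $\frac32S$-machine.

For small $\eps$, starting from Proposition~\ref{prop:base}, we obtain $S_k$-machines with $S_k=(3/2)^k|\log\eps|^2$ for all $k\geq0$. Their leaks are bounded by
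\[
\omega:=\sum_kC/S_k\leq C|\log\eps|^{-2}.
\]
Let $h_k$ be the periodic extension of the move $M^0$ of the $k$-th machine. Its period $\tau_k$ tends to infinity, since each $M^0$ contains many copies of the previous one. Let $\nu_k$ be the law of $h_k(\cdot+s)$ with $s$ uniform in $[0,\tau_k]$. Every $h_k$ is a concatenation of the rests and pulses of Section~\ref{sec:base}, so all its derivatives are bounded uniformly in $k$ and $\eps$. Along a subsequence, $\nu_k$ converges weakly to a shift invariant measure $\nu$ on a compact subset of $C^\infty(\R)$.

Let $U_t^\pm(h)$ be the value at $(0,0)$ of the solution started from $\pm\infty$ at time $-t$, and set
\[
\Omega_t(h)=\P\big(U_t^+(h)<n-\tfrac12\big)+\P\big(U_t^-(h)>\tfrac12\big)+\mathbf 1_{h(0)\neq0}.
\]
For $s\geq t$ we compare with the solutions started from the constants $n$ and $0$ at the beginning of the period. The definition of the leak gives
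\[
\int\Omega_t\,d\nu_k\leq\omega+2t/\tau_k.
\]
Since $f'$ is bounded below, $|U_t^\pm(h)-U_t^\pm(h')|\leq e^{Ct}\|h-h'\|_{L^1(-t,0)}$. Hence $\Omega_t$ is lower semicontinuous, and $\int\Omega_t\,d\nu\leq\omega$.

As $t\to\infty$, the function $\Omega_t$ increases to the corresponding expression $\Omega_\infty$ for $u^\pm(0,0)$. Therefore $\int\Omega_\infty\,d\nu\leq\omega$. Some ergodic component of $\nu$ satisfies the same bound. Taking it as the law of $h$ gives \eqref{maineq}.
\end{proof}

\begin{rmq}
The pair $(h(t+\cdot),u(t,\cdot))$ is a time-homogeneous Markov process. The solutions $u^+$ and $u^-$ provide two distinct invariant measures for it, both invariant under spatial translations and both with the same ergodic law of $h$. Restricted to a cylinder, $u^+$ and $u^-$ solve the same equation with the same noise and differ only in their boundary values. By \eqref{premain}, the effect of these values at the centre stays of order one however large the cylinder is.
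\end{rmq}

\appendix
\section{Proof of Lemma~\ref{lem:spde}}\label{app}

(i) Let $c_0=\|g'\|_\infty$. Since $u^3-v^3\geq\frac14(u-v)^3$ for $u\geq v$, the function $y=(u-v)_+$ satisfies
\[
\heat y\leq c_0y-\tfrac14y^3 .
\]
As in the maximum principle of \cite{MW}, the function
\[
C\big(1+s^{-1/2}+(X-x)^{-1}+(X+x)^{-1}\big)
\]
is a supersolution for large $C$. This gives the first claim. If $y$ vanishes initially, the term $s^{-1/2}$ can be omitted, so $y\leq C$ for $|x|\leq X-1$. On that interval we then compare with $Ce^{(c_0+1)s-X}\cosh x$.

\medskip

(ii) Let $u$ also denote the solution started from $u$. Let $\tilde u_i$ start from $u_i$, driven by $\xi$ on $[x_i-3L,x_i+3L]$ and by its own independent noise elsewhere. The $\tilde u_i$ are independent. By (i), $y_i=\tilde u_i-u$ is bounded by $Ce^{-3L/2}$ for $|x-x_i|\leq L+2$. The local energy inequality, which uses only $f'\geq-c_0$, bounds the integral of $|\partial_xy_i|^2$ over $[|P|-\frac12,|P|]\times[x_i-L-1,x_i+L+1]$ by $CLe^{-3L}$.

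Let $\chi_i$ be a smooth cut-off supported in this set and equal to $1$ on $\{|P|\}\times[x_i-L,x_i+L]$. Then $w=u+\sum_i\chi_iy_i$ has the same initial datum as $u$. It solves \eqref{eq} with an additional adapted source $d$, and
\[
|d|\leq C(1+u^2)|y_i|+C|\partial_xy_i|\quad\text{on }\operatorname{supp}\chi_i,\qquad d=0\quad\text{elsewhere}.
\]
By the moment bounds, $\E\|d\|_{L^2}^2\leq CkLe^{-3L}$. By Girsanov's theorem, the law of $\xi+d/\eps$ has relative entropy at most $\frac12\eps^{-2}\E\|d\|_{L^2}^2$ with respect to that of $\xi$. Pathwise uniqueness and Pinsker's inequality show that the laws of $w$ and $u$ are within $Ck\eps^{-1}e^{-L}$ in total variation. At the final time $w=\tilde u_i$ on $[x_i-L,x_i+L]$, which proves the claim.

\medskip

(iii) We use a coupling by change of measure, as in \cite{ATW}. Let $\tilde u$ start from $u$ and solve the equation with the additional source $d=-(\tilde u-v)/(1-s)$ for $s<1$, where $v$ denotes the solution started from $v$. By the comparison principle,
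\[
|\tilde u-v|(s)\leq(1-s)\,e^{c_0s}\,e^{s\partial_x^2}|u(0)-v(0)|.
\]
Hence $\tilde u=v$ from time $1$ on, and $\|d\|_{L^2}\leq C\|u(0)-v(0)\|_{L^1}$ almost surely. Let $\mathcal Z$ be the Girsanov density under which $\xi+d/\eps$ is a white noise. Then $\E\Theta(u^P)=\E[\mathcal Z\,\Theta(v^P)]$, and
\[
\operatorname{Var}\mathcal Z\leq\exp\big(C\eps^{-2}\|u(0)-v(0)\|_{L^1}^2\big)-1.
\]
The Cauchy--Schwarz inequality concludes.

\medskip

(iv) We may assume that the $L^1$ norm is at most $\eps$, because all left hand sides are bounded. Let $w=v+\chi\,(u-v)$, with $\chi$ supported in $(-4L,4L)$ and equal to $1$ on $[-3L,3L]$. Compare $u$ with $w$ by (ii) with $k=1$, and $w$ with $v$ by (iii). For increasing $\Theta$, apply this to $u\vee v$ in place of $u$. For $\E(u^P-v^P)_+(0)$ do the same with $\Theta(y)=y(0)$, which has bounded variance, and use (i) in place of (ii). \qed

\end{document}
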